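\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsfonts}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\half{\tfrac{1}{2}}
\def\G{{\Gamma}}
\def\dec{{\rm dec}}
\def\bs{\backslash}
\def\Acal{{\mathcal A}}
\def\Dcal{{\mathcal D}}
\def\Fcal{{\mathcal F}}
\def\Scal{{\mathcal S}}
\def\afrak{{\mathfrak a}}
\def\gfrak{{\mathfrak g}}
\def\mfrak{{\mathfrak m}}
\def\nfrak{{\mathfrak n}}
\def\pfrak{{\mathfrak p}}
\def\qfrak{{\mathfrak q}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\U{\operatorname{U}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\ad{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
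\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The cohomology of $\Acal_g$ beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\maketitle

\begin{abstract}
We determine the rational cohomology of the moduli space $\Acal_g$ of principally polarized abelian varieties in degree $<4g-10$, for $g\ge 10$, and in a slightly smaller range for $5\le g\le 9$. It is generated by the Chern classes of the Hodge bundle and the Hecke translates of the locus $\Acal_1\times\Acal_{g-1}$. The first unstable classes have degree $2g-2$ and correspond to the elliptic cusp forms of weight $2g$. Below that degree Borel's stability and vanishing theorems hold, which doubles their known range. As an application we show that for $g\ge 5$ the rational homology of $\Acal_g$ relative to the decomposable locus begins exactly in degree $\lfloor 3g/2\rfloor$.

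The proofs rest on a degree estimate for the layers of Franke's filtration and on the determination of the first two differentials between them.
\end{abstract}

\section*{Introduction}

A rational cohomology class on the moduli space $\Acal_g$ of principally polarized abelian varieties of genus $g$ is called \emph{tautological} if it is a polynomial in the Chern classes $\lambda_i$ of the Hodge bundle. Borel \cite{borel} proved that in low degree there are no other classes, and that cohomology with coefficients in a nontrivial irreducible algebraic representation of the symplectic group vanishes. His argument applies in degree $<g$ (see \cite{tshishiku}). The first natural candidate for a class that is not tautological is that of the locus $Z$ of products of an elliptic curve with an abelian variety of genus $g-1$. It has degree $2g-2$.

Our main result (Theorem \ref{thm:main}) says that up to about four times Borel's range, this locus accounts for everything. For $g\ge 10$, the cohomology of $\Acal_g$ in degree $<4g-10$ is generated by the $\lambda_i$ and the Hecke translates of $Z$. Modulo the tautological classes it is, in that range, a free module over the stable cohomology ring, with one generator of degree $2g-2$ for every elliptic cusp eigenform of weight $2g$. So there is no odd cohomology in this range, and every class is that of an explicit algebraic cycle. We also find that for $g\ge 5$ the class of $Z$ is tautological only when $g$ is $5$ or $7$ (Corollary \ref{cor:algebraic}). On the way we show that Borel's theorems hold in degree $<2g-2$ (Theorem \ref{thm:stable}), a bound that is optimal for $g=6$ and for all $g\ge 8$.

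The closest earlier result is due to Ta\"\i bi, who showed in the appendix of \cite{ht} that the \emph{intersection} cohomology of the Satake compactification is tautological in degree $<2g-2$, and who described it in all degrees by means of Arthur parameters (see also \cite{cpt}). The parameter responsible for our unstable classes occurs in that description. But intersection cohomology is only known in general to agree with the cohomology of $\Acal_g$ in degree $<g$, and from degree $2g$ on the two differ. The link between the translates of $Z$ and modular forms of weight $2g$ is due to Greer and Lian \cite{gl}. That $Z$ is not tautological in the Chow ring was proved for $g=6$ by Canning, Oprea and Pandharipande \cite{cop}, and for $g=12$ and even $g\ge 16$ by Iribar L\'opez \cite{iribar}. The point of our theorem is that it describes all of the cohomology of $\Acal_g$ in its range. It may be compared with the proof of the Noether--Lefschetz conjecture for orthogonal groups in \cite{blmm}.

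Our starting point was the paper of Van der Kallen and Looijenga \cite{kl}. They deduce from the Cohen--Macaulay property of the poset of unimodular decompositions that the rational homology of the pair $(\Acal_g,\Acal_{g,\dec})$ vanishes in degree $\le g-2$, where $\Acal_{g,\dec}$ is the decomposable locus. They also improve the stability range for the symplectic groups (Sierra and Wahl \cite{sw} have since obtained slope $2/3$ with integral coefficients). For $\Sp(2g,\ZZ)$ and rational coefficients we obtain the optimal form of both statements. The stability range has slope $2$ (Corollary \ref{cor:stab}), whereas for $g\ge 5$ the relative homology begins in degree $\lfloor 3g/2\rfloor$ (Theorem \ref{thm:dec}).

Theorem \ref{thm:main} uses Arthur's classification \cite{arthur}, and so shares its dependence on the twisted weighted fundamental lemma (see \cite{agikms}). Theorems \ref{thm:stable} and \ref{thm:dec} do not use it.
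\\

The central step is Lemma \ref{lemma:degree}, which leaves only four kinds of contributions to Franke's description of the cohomology. It sharpens, for the symplectic group, a root count of Li and Schwermer \cite{ls} that Grobner \cite{grobner} applied to Franke's filtration. Two of the four kinds have odd degree, and the remaining work consists in showing that these cancel and in recognizing what survives. Here we borrow two ideas. One is that the lowest residual class is detected by its constant term (Rohlfs and Speh \cite{rs}). The other is that special cycles restrict to modular symbols on the boundary (Funke and Millson \cite{fm}).

\section{The cohomology in low degree}\label{sec:main}

We write $\G$ for $\Sp(2g,\ZZ)$ and $\Scal_g$ for the Siegel space, so that $\Acal_g=\G\bs\Scal_g$. Let $\Lambda$ be the quotient of $\QQ[\lambda_1,\lambda_2,\dots]$, with $\deg\lambda_i=2i$, by the relations
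\[
(1+\lambda_1+\lambda_2+\cdots)(1-\lambda_1+\lambda_2-\cdots)=1.
\]
This is a polynomial ring on $\lambda_1,\lambda_3,\dots$. Its quotient $R_g:=\Lambda/(\lambda_i\mid i>g)$ is the cohomology ring of the compact dual of $\Scal_g$, and has the squarefree monomials in $\lambda_1,\dots,\lambda_g$ as a basis. So the ideal $(\lambda_g)\subset R_g$ is a copy of $R_{g-1}$ shifted by $2g$. The class $\lambda_g$ vanishes in $H^\bullet(\Acal_g;\QQ)$ \cite{geer}, and hence we have a ring homomorphism $R_{g-1}\to H^\bullet(\Acal_g;\QQ)$. An upper index will denote cohomological degree.

\begin{theorem}\label{thm:stable}
The map $\Lambda^k\to H^k(\Acal_g;\QQ)$ is bijective for $k<2g-2$ and injective for $k=2g-2$. If $V$ is a nontrivial irreducible algebraic representation of $\Sp_{2g}$, then $H^k(\Acal_g;V)=0$ for $k<2g-2$.
\end{theorem}

Let $[Z]\in H^{2g-2}(\Acal_g;\QQ)$ be the direct image of the fundamental class under $\Acal_1\times\Acal_{g-1}\to\Acal_g$. The Hecke algebra of the pair $(\Sp(2g,\QQ),\G)$ acts on the cohomology through finite algebraic correspondences. We denote by $s_g$ the dimension of the space of cusp forms of weight $2g$ for $\SL(2,\ZZ)$ and put
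\[
N_g:=\min\{4g-10,\ g(g+2)/4\}.
\]
This equals $4g-10$ for $g\ge 10$ and exceeds $2g-2$ for $g\ge 5$. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $g\ge 5$. The Hecke module generated by $[Z]$ contains a submodule $C_g$ of dimension $s_g$ such that the natural map
\[
R_{g-1}^k\oplus\big(\Lambda^{k-2g+2}\otimes C_g\big)\to H^k(\Acal_g;\QQ)
\]
is an isomorphism for all $k<N_g$.
\end{theorem}

\begin{corollary}\label{cor:algebraic}
Let $g\ge 5$. In degree $<N_g$, the rational cohomology of $\Acal_g$ vanishes in odd degree and is spanned by classes of algebraic cycles. The class $[Z]$ is tautological if and only if $g\in\{5,7\}$.
\end{corollary}
\begin{proof}
The first assertion is immediate. The Hecke algebra acts on the tautological classes by scalars, so $[Z]$ is tautological precisely when $s_g=0$. For $g\ge 5$ this happens for the weights $10$ and $14$ only.
\end{proof}

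The proofs use four results from the theory of automorphic forms, which are stated in Section \ref{sec:general}. Until Section \ref{sec:dec} we take complex coefficients. Let $\gfrak$ be the complexified Lie algebra of $\Sp(2g,\RR)$ and let $K=\U(g)$. We write $H^\bullet(B)$ for the $(\gfrak,K)$-cohomology of a module $B$, so that $H^\bullet(\CC)=R_g\otimes\CC$.

Fix an irreducible algebraic representation $V$. By a \emph{datum} for $V$ we mean
\begin{itemize}
\item[--] a standard Levi subgroup $M=\GL_{n_1}\times\cdots\times\GL_{n_r}\times\Sp_{2m}$ of $\Sp_{2g}$,
\item[--] irreducible summands $\pi_1,\dots,\pi_r,\sigma$ of level one of the discrete spectra of its factors, each $\pi_i$ being trivial on the positive real scalars,
\item[--] real numbers $\nu_1\ge\cdots\ge\nu_r\ge 0$,
\end{itemize}
such that the infinitesimal character $y\in\CC^g$ of
\[
\pi_{1,\infty}|\det|^{\nu_1}\otimes\cdots\otimes\pi_{r,\infty}|\det|^{\nu_r}\otimes\sigma_\infty
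\]
is conjugate to that of $V$. So the $y_j$ are nonzero integers with distinct absolute values, and for trivial $V$ these absolute values are $1,\dots,g$. We call the first $g-m$ coordinates \emph{linear} and the others \emph{symplectic}. We denote by $\ell$ the number of roots of the unipotent radical on which $y$ is positive.

According to Theorem \ref{thm:franke}, $H^\bullet(\Acal_g;V)$ is assembled from the \emph{contributions} of the data, and a contribution is the cohomology of the Levi factors shifted by $\ell$. If it is nonzero, then by Theorem \ref{thm:vz}, $\sigma_\infty$ has a \emph{type}
\[
\U(p_1,q_1)\times\cdots\times\U(p_t,q_t)\times\Sp(2b,\RR).
\]
We then put $a:=g-b$ and $a':=m-b=\sum_i(p_i+q_i)$, and we let $u$ be the number of positive linear coordinates of $y$.

\begin{lemma}\label{lemma:degree}
If a datum contributes in degree $k$, then $2u+a'\ge a$ and
\[
k\ge (2u+a')\,b+\tfrac14a(a+2).
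\]
Moreover, the $\nu_i$ are positive and every factor $\GL_{n_i}$ has at least $n_i/2$ positive coordinates.
\end{lemma}
\begin{proof}
Let $n:=a-a'$ be the number of linear coordinates. Since $\pi_{i,\infty}$ is unitary and $y$ is real, the coordinates of the $i$th factor lie symmetrically about $\nu_i$. This defines an involution $j\mapsto\bar\jmath$ of the linear indices, with $y_j+y_{\bar\jmath}=2\nu_i$. No such sum is zero, and so $\nu_i>0$. This proves the last assertion and gives $2u\ge n$.

Next we estimate $\ell$. The involution permutes the $n(n+1)/2$ roots $\varepsilon_j+\varepsilon_{j'}$ with $j\le j'$ linear, and fixes at least $n/2$ of them. The values of $y$ on such a root and on its image have positive sum. So $y$ is positive on at least $n(n+2)/4$ of these roots.

Now let $j$ be linear with $y_j>0$ and let $j'$ be symplectic. Then $y$ is positive on at least one of the two roots $\varepsilon_j\pm\varepsilon_{j'}$. The numbers $1,\dots,b$ occur among the $|y_{j'}|$, so that $y_j>b$, and for those $b$ indices $y$ is positive on both roots. Hence
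\[
\ell\ge\tfrac14n(n+2)+u(a'+2b)\ge \tfrac14n(n+2)+\half na'+2ub.
\]
By Theorem \ref{thm:vz}, the cohomology of $\sigma_\infty$ begins in degree
\[
a'b+\half a'(a'+1)-\textstyle\sum_ip_iq_i\ \ge\ a'b+\tfrac14a'(a'+2).
\]
Adding the two inequalities gives the lemma.
\end{proof}

In particular, $k\ge h(a)$, where $h(a):=a(g-a)+\frac14a(a+2)$. This function is concave, and
\[
h(2)=2g-2,\qquad h(4)=4g-10,\qquad h(g)=g(g+2)/4.
\]

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We may assume that $g\ge 2$. Consider a datum that contributes in a degree $k<2g-2$. We have $\lceil h(g)\rceil\ge 2g-2$ for every $g\ge 2$, and so by concavity $a\le 1$.

Suppose that $a=1$. If $r>0$, then $u=1$ and Lemma \ref{lemma:degree} gives $k>2g-2$. If $r=0$, then $\sigma_\infty$ has type $\U(1)\times\Sp(2g-2,\RR)$ and $k\ge g$. So $g\ge 3$, and this contradicts Theorem \ref{thm:freitag}.

It follows that $a=0$. Then $V$ is trivial and the datum is that of the constant functions. The theorem now follows from Theorem \ref{thm:franke} and the exact sequence \eqref{eq:les} that accompanies it, since $\Lambda\to R_g$ is bijective in degree $\le 2g$.
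\end{proof}

From now on $V$ is trivial and $g\ge 5$. We let $f$ run over the $s_g$ normalized cusp eigenforms of weight $2g$. We denote by $\pi_f$ the automorphic representation of $\GL_2$ defined by $f$, and by $\psi_f$ the Arthur parameter $\pi_f[2]\oplus 1[2g-3]$. Its archimedean packet has three members, of types $\U(p,q)\times\Sp(2g-4,\RR)$ with $p+q=2$. Let $J$ be the one with $p=q=1$. By Theorem \ref{thm:vz},
\begin{equation}\label{eq:HJ}
H^k(J)\cong\big(H^\bullet(\PP^1)\otimes R_{g-2}\big)^{k-2g+2}.
\end{equation}

\begin{lemma}\label{lemma:list}
A datum that contributes in some degree $<N_g$ is one of the following.
\begin{enumerate}
\item[(i)] The constant functions. They contribute $R_g$.
\item[(ii)] $r=0$, $\sigma$ has parameter $\psi_f$ and $\sigma_\infty=J$. There is at most one such datum for each $f$, and it contributes $H^\bullet(J)$.
\item[(iii)] $M=\GL_1\times\Sp_{2g-2}$, with trivial representations and $\nu_1=g$. This contributes $R_{g-1}$, shifted by $2g-1$.
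\item[(iv)] $M=\GL_2\times\Sp_{2g-4}$, with $\pi_1=\pi_f$, $\sigma$ trivial and $\nu_1=\half$. This contributes $R_{g-2}$, shifted by $2g-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take for the type of $\sigma_\infty$ the one provided by Theorem \ref{thm:arthur} and use the notation of that theorem. For $4\le a\le g$ we have $h(a)\ge N_g$. So $a\le 3$ and $b\ge 2$. If $t_0>1$, then $a'\ge 2b+1\ge 5$, which is impossible. Hence $t_0=1$, and $a'=\half\sum_{j\ge 1}t_jd_j$ is even.

If $2u+a'\ge 4$, then Lemma \ref{lemma:degree} gives $k\ge 4g-6$ for $a=2$ and $k>4g-9$ for $a=3$. This excludes $a=3$, since $2u+a'$ is even and at least $a$. It also shows that $2u+a'=2$ when $a=2$. The case $a=0$ gives (i). The case $a=1$ forces $a'=0$ and gives (iii), with $\ell=2g-1$.

Let $a=2$ and $a'=0$. Then $\sigma$ is trivial, and the two linear coordinates have absolute values $g$ and $g-1$. Only one of them is positive. So they belong to a single factor $\GL_2$ and are equal to $g$ and $1-g$. This means that $\nu_1=\half$ and that $\pi_1=\pi_f$ for some $f$. We have $\ell=2g-2$, and the factor $\GL_2$ has one-dimensional cohomology, placed in degree $1$. This is (iv).

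Finally, let $a=a'=2$. The parameter of $\sigma$ is then $\tau[d]\oplus 1[2g-3]$, where either $\tau$ is orthogonal on $\GL_4$ and $d=1$, or $\tau$ lives on $\GL_2$ and $d=2$. In the first case $\tau$ would be the tensor product of two cusp forms of level one and weights $2g$ and $2$, and there is no such form of weight $2$. In the second case $\tau=\pi_f$ for some $f$. Since $g\ge 5$, Theorem \ref{thm:freitag} rules out the two members of the packet other than $J$. This is (ii).
\end{proof}

The contributions (i) and (ii) have even degree, and (iii) and (iv) have odd degree. The next two propositions, which are proved in Sections \ref{sec:eis} and \ref{sec:product}, tell us what becomes of them. We let $P$ be the standard parabolic subgroup with Levi factor $\GL_2\times\Sp_{2g-4}$.

\begin{proposition}\label{prop:die}
For every $f$ the datum {\rm (ii)} exists. Denote the corresponding space of automorphic forms by $J_f$. The constant terms along $P$ of the members of $J_f$ are orthogonal on $\SL(2,\ZZ)\bs\SL(2,\RR)$ to $\pi_{f'}$ for $f'\ne f$. For every $k$, the kernel of $H^k(J_f)\to H^k(\Acal_g)$ has dimension at least $\dim R_{g-2}^{k-2g}$.
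\end{proposition}

Let $c_f\in H^{2g-2}(\Acal_g)$ be the image of a generator of $H^{2g-2}(J_f)$.

\begin{proposition}\label{prop:product}
Suppose that $[Z]$ is the sum of a tautological class and $\sum_f\alpha_fc_f$. Then every $\alpha_f$ is nonzero. Moreover, $\kappa c_f\ne 0$ whenever $\kappa\in\Lambda\otimes\CC$ has nonzero image in $H^\bullet(\Acal_{g-2})$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the exact sequence \eqref{eq:les} and let $k<N_g$. By Lemma \ref{lemma:list},
\[
\dim H^k(\Fcal/\Fcal_2)\le\dim R_{g-1}^{k+1-2g}+s_g\dim R_{g-2}^{k+1-2g}.
\]
On the other hand, the kernel of $H^{k+1}(\Fcal_2)\to H^{k+1}(\Acal_g)$ contains the degree $k+1$ part of the ideal $(\lambda_g)\subset R_g$, together with the subspaces given by Proposition \ref{prop:die}. These lie in different summands of $H^{k+1}(\Fcal_2)$, and their dimensions add up to at least the right hand side. So the connecting map is injective on $H^k(\Fcal/\Fcal_2)$, and we have found its entire image, with equality in Proposition \ref{prop:die}.

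In view of \eqref{eq:HJ} it follows that
\[
H^k(\Acal_g)=(R_{g-1}^k\otimes\CC)\oplus\bigoplus_fB_f^k,\qquad \dim B_f^k=\dim R_{g-2}^{k-2g+2}\qquad(k<N_g),
\]
where $B_f^k$ is the image of $H^k(J_f)$. In particular, the hypothesis of Proposition \ref{prop:product} is satisfied.

Since $k-2g+2<2g-8$, the ring $\Lambda$ agrees with $R_{g-2}$ in degree $k-2g+2$. By Theorem \ref{thm:stable} it also embeds in $H^\bullet(\Acal_{g-2})$ in that degree. Proposition \ref{prop:product} now shows that multiplication by $c_f$ is an injection of $\Lambda^{k-2g+2}\otimes\CC$ in $B_f^k$, and hence a bijection.

The Hecke algebra acts on the tautological classes and on the various $c_f$ through distinct characters, and the first of these is rational. So the $c_f$ span the complexification of a rational Hecke submodule $C_g$. As all the $\alpha_f$ are nonzero, $C_g$ lies in the Hecke module generated by $[Z]$.
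\end{proof}

\begin{remark}
For $g\ge 10$ the bound $4g-10$ cannot be improved. Let $\pi$ come from a cusp eigenform of weight $2g-2$. The sign character of the parameter $\pi[4]\oplus 1[2g-7]$ is trivial, and so by Arthur's multiplicity formula its member of type $\U(2,2)\times\Sp(2g-8,\RR)$ occurs in the discrete spectrum. This member has cohomology in degree $4g-10$. The proof above determines the kernel of $H^{4g-10}(\Fcal_2)\to H^{4g-10}(\Acal_g)$, and shows that this class survives. Its Hecke eigenvalues differ from those in Theorem \ref{thm:main}.
\end{remark}

\section{Generalities on automorphic cohomology}\label{sec:general}

This section contains the statements of the results quoted above.

Let $\Fcal$ be the space of automorphic forms on $\G\bs\Sp(2g,\RR)$ whose generalized infinitesimal character is that of $V$, and let $\Fcal_2\subset\Fcal$ consist of the square integrable ones. Then $\Fcal_2$ is the direct sum of the $\sigma_\infty$, taken over the data with $r=0$.

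For any datum, write the real Lie algebra of $M$ as $\mfrak\oplus\afrak$, with $\afrak$ the split center, and put $K_M:=K\cap M(\RR)$. Let $\pi_\infty$ be the tensor product of the $\pi_{i,\infty}$ and $\sigma_\infty$, and let $\nfrak$ be the Lie algebra of the unipotent radical. By Kostant's theorem, exactly one irreducible constituent $F$ of $H^\bullet(\nfrak;V)$ has infinitesimal character opposite to $y$ (after the usual shift), and it has degree $\ell$. For normalized induction we have \cite[III.3.3]{bw}
\begin{equation}\label{eq:induced}
H^\bullet\big(\Ind(\pi_\infty|\det|^\nu)\otimes V\big)\cong H^{\bullet-\ell}(\mfrak,K_M;\pi_\infty\otimes F)\otimes\textstyle\bigwedge^\bullet\afrak^*.
\end{equation}
This formula holds without any positivity condition on $\nu$. By the \emph{contribution} of the datum we mean $H^{\bullet-\ell}(\mfrak,K_M;\pi_\infty\otimes F)$. It is the cohomology, with coefficients in $V$, of the module that is induced from the tensor product of $\pi_\infty|\det|^\nu$ and the polynomial functions on $\afrak$.

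\begin{theorem}[Franke {\cite[Thms.\ 14, 18 and 19]{franke}}]\label{thm:franke}
There is a Hecke equivariant isomorphism $H^\bullet(\Acal_g;V)\cong H^\bullet(\Fcal\otimes V)$. The module $\Fcal/\Fcal_2$ has a finite filtration such that the cohomology of the associated graded module, with coefficients in $V$, is a direct summand of the sum of the contributions of the data with $r>0$.
\end{theorem}

The first step of Franke's filtration is the one with $\nu=0$. It equals $\Fcal_2$ here because the infinitesimal character is regular, as we saw in the proof of Lemma \ref{lemma:degree}. We use the theorem through the exact sequence
\begin{equation}\label{eq:les}
H^{k-1}(\Fcal/\Fcal_2\otimes V)\to H^k(\Fcal_2\otimes V)\to H^k(\Acal_g;V)\to H^k(\Fcal/\Fcal_2\otimes V).
\end{equation}

\begin{theorem}[Vogan--Zuckerman \cite{vz}]\label{thm:vz}
An irreducible unitary representation of $\Sp(2m,\RR)$ that has nonzero cohomology with coefficients in an irreducible finite dimensional representation is a module $A_\qfrak(\mu)$. The real Levi subgroup of $\qfrak$, which we call its type, has the form $\prod_i\U(p_i,q_i)\times\Sp(2b,\RR)$, with $b+\sum_i(p_i+q_i)=m$. The infinitesimal character of $A_\qfrak(\mu)$ has $1,\dots,b$ among its coordinates. Its cohomology is that of the compact dual of the symmetric space of its type, shifted by
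\[
\half m(m+1)-\half b(b+1)-\textstyle\sum_ip_iq_i.
\]
If $b=m$, then the representation is trivial.
\end{theorem}

\begin{theorem}[Freitag]\label{thm:freitag}
Let $0<a<g/2$, with $a$ not divisible by $4$. Then $\Fcal_2$ has no summand of type $\U(a)\times\Sp(2g-2a,\RR)$, where $\U(a)$ is compact.
\end{theorem}

Indeed, the lowest $K$-type of such a summand or of its complex conjugate gives a nonzero holomorphic vector valued Siegel modular form for $\G$, of weight
\[
(\mu_1+g+1,\dots,\mu_a+g+1,a,\dots,a).
\]
Since $2a<g$, this form is singular. It is then a linear combination of theta series with harmonic coefficients of positive even unimodular lattices of rank $2a$ (see \cite{freitag} and \cite{weissauer}). Such lattices exist only if $4$ divides $a$.

The last result is Arthur's classification \cite{arthur} in level one. It is combined here with the identification of the archimedean packets in \cite{amr}, and may be found in this form in \cite[Ch.\ 8]{cl} and in the appendix of \cite{ht}.

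\begin{theorem}[Arthur]\label{thm:arthur}
Let $\sigma$ be a discrete automorphic representation of $\Sp_{2m}$ of level one whose infinitesimal character is that of a finite dimensional representation. Then $\sigma$ has multiplicity one, and it has a parameter
\[
\tau_0[d_0]\oplus\tau_1[d_1]\oplus\cdots\oplus\tau_e[d_e],\qquad \textstyle\sum_jt_jd_j=2m+1,
\]
which determines its Hecke eigenvalues and is determined by them. Here $\tau_j$ is a self-dual cuspidal representation of $\GL_{t_j}$ of level one, orthogonal if $d_j$ is odd and symplectic if $d_j$ is even. The numbers $t_0$ and $d_0=2b+1$ are odd, and $t_jd_j$ is divisible by $4$ for $j\ge 1$. The component $\sigma_\infty$ is an $A_\qfrak(\mu)$ whose type is the product of $\Sp(2b,\RR)$ and, for each $j\ge 0$, of $\lfloor t_j/2\rfloor$ groups $\U(p,q)$ with $p+q=d_j$.
\end{theorem}

In Lemma \ref{lemma:list} we also used the following fact \cite[Ch.\ 4]{cr}. An orthogonal cuspidal representation of $\GL_4$ of level one with infinitesimal character $(\pm w_1,\pm w_2)$, where $w_1>w_2>0$ are integers, is the tensor product of two elliptic cusp eigenforms of level one and weights $w_1\pm w_2+1$.

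\section{The Eisenstein series of a cusp form of weight $2g$}\label{sec:eis}

We fix $f$ and prove Proposition \ref{prop:die}. Let $D$ be the archimedean component of $\pi_f$, and let $I(s)$ be the $(\gfrak,K)$-module induced from the representation $D|\det|^s\otimes 1$ of $P(\RR)$. We realize these modules on one and the same space of functions on $K$, and identify $I(s)$ with the level one part of the adelic representation induced from $\pi_f|\det|^s\otimes 1$. A vector $v$ defines an Eisenstein series $E(v,s)$, which is meromorphic in $s$ \cite{mw}.

\begin{lemma}\label{lemma:pole}
The Eisenstein series has a pole at $s=\half$. Its leading Laurent coefficient maps $I(\half)$ onto a submodule $J_f\cong J$ of $\Fcal_2$ with parameter $\psi_f$.
\end{lemma}
\begin{proof}
The part of the constant term of $E(v,s)$ along $P$ that is cuspidal on $\GL_2$ is $v+c(s)T(s)v$. Here $T(s)$ is the archimedean intertwining integral and $c(s)$ is the product of the Gindikin--Karpelevich factors at the finite primes:
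\[
c(s)=\frac{\zeta(2s)}{\zeta(2s+1)}\prod_{|j|\le g-2}\frac{L(s+j,\pi_f)}{L(s+j+1,\pi_f)}
=\frac{\zeta(2s)}{\zeta(2s+1)}\cdot\frac{L(s-g+2,\pi_f)}{L(s+g-1,\pi_f)}.
\]
At $s=\half$ the last quotient is $L(2,f)/L(2g-1,f)$ in the classical normalization. The Euler product for $f$ converges absolutely at $2g-2$ and at $2g-1$, and so the functional equation gives
\begin{equation}\label{eq:nonzero}
L(2g-2,f)\ne 0,\qquad L(2,f)\ne 0.
\end{equation}
Thus $c(s)$ has a pole at $\half$. An intertwining integral has no zeros as an operator, as one sees by applying it to a section supported in the big cell. So $E$ has a pole at $\half$. As $I(\half)$ is finitely generated, there is a maximal pole order $n\ge 1$. Write
\[
E(v,\half+t)=t^{-n}\big(E_0(v)+tE_1(v)+\cdots\big).
\]
Then $E_0:I(\half)\to\Fcal$ is a nonzero homomorphism.

The cuspidal exponents of $E(v,s)$ are obtained by inserting a block $(s,s)$ or $(-s,-s)$, belonging to $\pi_f$, somewhere in the exponent $(2-g,\dots,-2,-1)$ of the trivial representation of $\Sp_{2g-4}$. The term in which $(s,s)$ comes first is a constant term of the section $v$ itself. It is holomorphic and therefore absent from $E_0(v)$. For every other exponent all partial sums are negative at $s=\half$, because $(2-g)+1<0$. By Langlands' criterion \cite[I.4.11]{mw}, $E_0(v)$ is square integrable.

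The Hecke eigenvalues of $E_0(v)$ are those of $\psi_f$. By Theorems \ref{thm:arthur} and \ref{thm:freitag}, the image of $E_0$ is then a single copy of $J$.
\end{proof}

The formula for the constant term also proves the orthogonality assertion of Proposition \ref{prop:die}.

We now compute with \eqref{eq:induced}, in which $\ell=2g-2$ for $I(\half)$ and $\ell=2g-3$ for $I(-\half)$. The factor $\GL_2$ supplies one class of degree $1$, and $\afrak$ has dimension one. So the even degree part of $H^\bullet(I(\half))$ is the part that involves $\bigwedge^1\afrak^*$, and it is a copy of $R_{g-2}$ shifted by $2g$. The even degree part of $H^\bullet(I(-\half))$ is the part that involves $\bigwedge^0\afrak^*$, and it is a copy of $R_{g-2}$ shifted by $2g-2$.

The isomorphism \eqref{eq:induced} is given by restriction to $P$, and so $R_g$ acts through its restriction to $P$. As $\GL(2,\RR)$ has no continuous cohomology in positive even degree, this restriction is the natural surjection $R_g\to R_{g-2}$. Hence the even degree part of $H^\bullet(I(-\half))$ is generated as an $R_g$-module by the line $H^{2g-2}(I(-\half))$.

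\begin{lemma}\label{lemma:local}
The map $H^k(I(\half))\to H^k(J_f)$ induced by $E_0$ is injective for even $k$.
\end{lemma}
\begin{proof}
The transpose of $E_0$ is an embedding $J_f^\vee\to I(-\half)$. By Poincar\'e duality for $(\gfrak,K)$-cohomology, it suffices to show that this embedding is surjective on cohomology of even degree. By the preceding discussion we only need that it is nonzero in degree $2g-2$.

It follows from \eqref{eq:HJ} and duality that $J_f^\vee$ has a nonzero cocycle of degree $2g-2$. We claim that $I(-\half)$ has no nonzero cochains of lower degree, so that this cocycle cannot become a coboundary. Let $\pfrak$ be the complexified tangent space of $\Scal_g$, which is the sum of $\Sym^2\CC^g$ and its dual. By Frobenius reciprocity the cochains of degree $j$ are given by $\Hom_{K_M}(\bigwedge^j\pfrak,D)$. The weights of $\SO(2)\subset\GL(2,\RR)$ in $D$ have absolute value $\ge 2g$. Its weights in $\CC^g$ are $1,-1,0,\dots,0$. So in $\pfrak$ the weights $2$ and $-2$ each occur twice, and the other weights are $0$ and $\pm 1$. The weights in $\bigwedge^j\pfrak$ therefore have absolute value $\le j+2$, and the claim follows.
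\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:die}]
Only the assertion about the kernel is left. Let $\tilde I$ be the module $I(\half+t)$ over $\CC[t]/(t^2)$, so that we have an exact sequence
\[
0\to I(\half)\xrightarrow{\ t\ }\tilde I\to I(\half)\to 0.
\]
This sequence is induced from the nontrivial self-extension of a character of $\afrak$. In terms of \eqref{eq:induced} its connecting map is therefore the exterior product with a generator of $\afrak^*$. So $t$ maps every class of even degree to zero in $H^\bullet(\tilde I)$.

The map $v_0+tv_1\mapsto E_1(v_0)+E_0(v_1)$ is a homomorphism $\tilde I\to\Fcal$, and its composite with $t$ is $E_0$. So for even $k$, the image of $H^k(I(\half))$ in $H^k(J_f)$ maps to zero in $H^k(\Fcal)=H^k(\Acal_g)$. By Lemma \ref{lemma:local} this image has dimension $\dim R_{g-2}^{k-2g}$.
\end{proof}

\section{The locus of products}\label{sec:product}

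We prove Proposition \ref{prop:product} by restricting $[Z]$ to a boundary stratum. Let $L=\ZZ^{2g}$ have the symplectic basis $e_1,e_{-1},\dots,e_g,e_{-g}$. The class $[Z]$ is Poincar\'e dual to the locally finite family of submanifolds
\[
\Scal(U)\times\Scal(U^\perp)\subset\Scal_g,
\]
where $U$ runs over the unimodular sublattices of $L$ of rank two and $\Scal(U)$ is the Siegel space of $U$. The group $P$ is the stabilizer of $W:=\la e_1,e_2\ra$. Let $N$ be its unipotent radical and $\nfrak$ the Lie algebra of $N$, and put
\[
\Delta:=\SL(2,\ZZ)\ltimes N(\ZZ),\qquad \Delta':=\big(\SL(2,\ZZ)\times\Sp(2g-4,\ZZ)\big)\ltimes N(\ZZ).
\]
The cohomology of $N(\ZZ)$ is that of $\nfrak$, and the Levi factor acts semisimply on the complex $\bigwedge^\bullet\nfrak^*$. Hence
\begin{equation}\label{eq:levi}
H^k(\Delta')=\bigoplus_jH^{k-j}\big(\SL(2,\ZZ)\times\Sp(2g-4,\ZZ);H^j(\nfrak)\big)
\end{equation}
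as a module over the cohomology of $\Sp(2g-4,\ZZ)$, and similarly for $\Delta$.

The space $\nfrak^*$ has a basis $z_{ik}$ (with $i=1,2$ and $1\le k\le 2g-4$), $x_{11}$, $x_{12}$, $x_{22}$, for which
\[
dz_{ik}=0,\qquad dx_{ij}=\Omega_{ij}:=\textstyle\sum_{k,l}\omega^{kl}z_{ik}\wedge z_{jl}.
\]
Here $\omega$ is the symplectic form in genus $g-2$, and $\GL_2$ acts on the indices $i$ and $j$. Let $N_1\subset N$ be the stabilizer of $U_1:=\la e_1,e_{-1}\ra$. Its Lie algebra is defined by the vanishing of $x_{12}$ and the $z_{1k}$. So up to a nonzero factor, the Poincar\'e dual of $N_1(\ZZ)\bs N_1(\RR)$ in $N(\ZZ)\bs N(\RR)$ is the class of
\[
\eta:=x_{12}\wedge\Omega_{11}^{g-2}.
\]

\begin{lemma}\label{lemma:eta}
The space $H^{2g-3}(\nfrak)$ contains a copy of the representation $\Sym^{2g-2}$ of $\SL_2$ on which $\Sp_{2g-4}$ acts trivially, and in which $\eta$ corresponds to the monomial $X^{2g-3}Y$.
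\end{lemma}
\begin{proof}
The cochain $\xi:=x_{11}\wedge\Omega_{11}^{g-2}$ spans the weight space of weight $(2g-2,0)$ for $\GL_2$ in the whole of $\bigwedge^\bullet\nfrak^*$. So it is closed and not exact. It is a highest weight vector and is invariant under $\Sp_{2g-4}$; we let it correspond to $X^{2g-2}$. The lowering operator takes $\xi$ to
\[
2\eta+2(g-2)\,x_{11}\wedge\Omega_{12}\wedge\Omega_{11}^{g-3}.
\]
Since
\[
d(x_{11}\wedge x_{12}\wedge\Omega_{11}^{g-3})=\eta-x_{11}\wedge\Omega_{12}\wedge\Omega_{11}^{g-3},
\]
this is cohomologous to $(2g-2)\eta$.
\end{proof}

\begin{lemma}\label{lemma:symbol}
The restriction of $[Z]$ to $\Delta$ lies in $H^1(\SL(2,\ZZ);\Sym^{2g-2})$. It is a nonzero multiple of the Poincar\'e dual of the modular symbol $\{0,\infty\}\otimes X^{2g-3}Y$.
\end{lemma}
\begin{proof}
In horospherical coordinates, $\Scal_g$ is the product of $N(\RR)$, the cone of positive quadratic forms on $W$, and $\Scal_{g-2}$. The second coordinate is the restriction to $W$ of the Hodge metric. Choose an indecomposable point $\tau_0\in\Scal_{g-2}$. Regard the forms of determinant one as the upper half plane, and let $\mathbb H_0$ be obtained from it by removing an $\SL(2,\ZZ)$-invariant family of small open horoballs at the cusps. For $\epsilon>0$ the group $\Delta$ acts properly on the contractible space
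\[
\Sigma:=N(\RR)\times\epsilon\mathbb H_0\times\{\tau_0\}.
\]
So $\Delta\bs\Sigma$ computes the cohomology of $\Delta$.

Since $\mathbb H_0$ is compact modulo $\SL(2,\ZZ)$, the following holds uniformly on $\Sigma$ as $\epsilon\to 0$. The lattice $W$ has a basis whose Hodge lengths tend to zero, whereas the lengths of the vectors of $L-W$ stay bounded from below. We fix a small $\epsilon$.

Suppose that $\Scal(U)\times\Scal(U^\perp)$ meets $\Sigma$. At a common point the decomposition $L=U\oplus U^\perp$ is orthogonal for the Hodge metric. The two projections of a short vector are short, and so
\[
W=(W\cap U)\oplus(W\cap U^\perp).
\]
If $W\cap U$ were zero, then $U$ would define a decomposition of $\tau_0$. So both summands have rank one. After applying an element of $\SL(2,\ZZ)$ we may assume that they are spanned by $e_1$ and $e_2$, and then an element of $N(\ZZ)$ takes $U$ to $U_1$. So the relevant $U$ make up a single $\Delta$-orbit.

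The submanifold $\Scal(U_1)\times\Scal(U_1^\perp)$ is the product of $N_1(\RR)$, the diagonal forms, and $\Scal_{g-2}$. It meets $\Sigma$ transversally, in the product of $N_1(\RR)$ and the part in $\mathbb H_0$ of the geodesic from $0$ to $\infty$. Its stabilizer in $\Delta$ is $\{\pm 1\}\ltimes N_1(\ZZ)$. So the restriction of $[Z]$ is a nonzero multiple of the class dual to this geodesic with coefficient $\eta$. Now apply Lemma \ref{lemma:eta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
Given a class in $H^{2g-2}(\Acal_g)$, restrict it to $\Delta$, take its component in $H^1(\SL(2,\ZZ);\Sym^{2g-2})$, and pair this with the Eichler--Shimura class of $f$ (which decays rapidly at the cusp). This defines a linear form $\phi_f$. By Lemma \ref{lemma:symbol}, $\phi_f([Z])$ is a nonzero multiple of
\[
\int_0^{i\infty}f(\tau)\tau^{2g-3}\,d\tau,
\]
and hence of $L(2g-2,f)$. So it is nonzero by \eqref{eq:nonzero}.

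If a class is represented by a cocycle with values in $\Fcal$, then its restriction to $\Delta$ is represented by the constant term of that cocycle along $P$. So $\phi_f$ is computed by Petersson products of this constant term with vectors of $\pi_f$. It follows that $\phi_f$ vanishes on the tautological classes and, by Proposition \ref{prop:die}, on $c_{f'}$ for $f'\ne f$. Hence
\[
\alpha_f\,\phi_f(c_f)=\phi_f([Z])\ne 0.
\]
This proves the first assertion.

It also shows that the restriction of $c_f$ to $\Delta'$ has a nonzero component $\gamma\otimes 1$ in the summand
\[
H^1(\SL(2,\ZZ);\Sym^{2g-2})\otimes H^\bullet(\Acal_{g-2})
\]
of \eqref{eq:levi}. As $\SL(2,\ZZ)$ has no rational cohomology in positive degree, the restriction of $\lambda_i$ to $\Delta'$ is the pull-back of the class $\lambda_i$ on $\Acal_{g-2}$. So the component of $\kappa c_f$ in this summand is $\gamma\otimes\kappa$, and the second assertion follows.
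\end{proof}

\section{Relation to the complex of unimodular decompositions}\label{sec:dec}

We return to rational coefficients, and first record what the results of Section \ref{sec:main} say about homological stability.

\begin{corollary}\label{cor:stab}
The map $H_k(\Sp(2g,\ZZ);\QQ)\to H_k(\Sp(2g+2,\ZZ);\QQ)$ is bijective for $k<2g-2$ and surjective for $k=2g-2$. For $g\ge 5$ its kernel in degree $2g-2$ has dimension $s_g$.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{thm:stable} for $g$ and $g+1$, and the second from Theorem \ref{thm:main}.
\end{proof}

One might now expect the relative homology of $(\Acal_g,\Acal_{g,\dec})$ to vanish below a line of slope $2$ as well. This is prevented by the classes $\lambda_1$ in genus $2$ and $\lambda_2$ in genus $3$.

\begin{theorem}\label{thm:dec}
For $g=3$ and for $g\ge 5$, the lowest degree in which $H_\bullet(\Acal_g,\Acal_{g,\dec};\QQ)$ is nonzero is $\lfloor 3g/2\rfloor$.
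\end{theorem}
\begin{proof}
Orthogonal sum makes the rational chains of $\bigsqcup_gB\Sp(2g,\ZZ)$ an $E_\infty$-algebra $A$, graded by the genus. By \cite[\S 17]{gkrw}, its derived indecomposables in genus $g$ have the $\G$-equivariant homology of the cone on the poset $\Dcal_+(L)$ of strict unimodular decompositions of $L$, taken relative to that poset. Van der Kallen and Looijenga \cite[\S 3]{kl} show that $\Dcal_+(L)$ indexes a $\G$-invariant Leray covering of the decomposable locus in $\Scal_g$. So the homology of the derived indecomposables is $H_\bullet(\Acal_g,\Acal_{g,\dec})$.

In characteristic zero we may replace $A$ by a commutative differential graded algebra. Its derived quotient by the class of a point in genus one has homology $H_\bullet(\Acal_g,\Acal_{g-1})$ in genus $g$, and has the same derived indecomposables as $A$ in genus $\ge 2$. We compute these with the minimal Lie model of the quotient, which is dual to the Harrison complex of its minimal $C_\infty$-model. This is a free graded Lie algebra with the following properties.
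\begin{itemize}
\item[--] Its generators of genus $n\ge 2$ and degree $k+1$ form the space $H^k(\Acal_n,\Acal_{n-1})$. There are none of genus one.
\item[--] Its differential has degree $1$, preserves the genus and increases the bracket length.
\item[--] Its cohomology in genus $g\ge 2$ and degree $k+1$ is $H^k(\Acal_g,\Acal_{g,\dec})$.
\end{itemize}

Define the \emph{excess} of a homogeneous element to be its degree minus $3/2$ times its genus. The cohomology of $\Acal_2$ is spanned by $1$ and $\lambda_1$, and that of $\Acal_3$ in degree $\le 5$ by $1$, $\lambda_1$ and $\lambda_1^2$ \cite{hain}. So there is just one generator $x$ of genus $2$. It has degree $3$ and excess $0$. The lowest generator $y$ of genus $3$ has degree $5$ and excess $\half$. By Theorem \ref{thm:stable} the map $H^k(\Acal_4)\to H^k(\Acal_3)$ is bijective for $k\le 5$, and so the generators of genus $4$ have excess $\ge 1$. For $n\ge 5$, the first assertion of Corollary \ref{cor:stab} shows that the generators of genus $n$ have degree $\ge 2n-2$, and hence positive excess.

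Thus $x$ is the only generator whose excess is not positive. Being of odd degree, it generates the Lie algebra spanned by $x$ and $[x,x]$. So in genus $g\ne 2,4$ every element has positive excess. This excess is at least $\half$ for odd $g$ and at least $1$ for even $g$, which gives the vanishing in degree $<\lfloor 3g/2\rfloor$.

There are no brackets of genus $\le 3$, so $x$ and $y$ are closed. The elements $(\ad x)^jy$ and $(\ad x)^j[y,y]$ are then closed as well, and they are nonzero because they involve the words $x^jy$ and $x^jy^2$. They have genus $2j+3$ and $2j+6$, and excess $\half$ and $1$. This is the least possible excess in their genus, and so they are not exact.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amr} N.~Arancibia, C.~M\oe glin, D.~Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann.\ Fac.\ Sci.\ Toulouse Math.\ 27 (2018).

\bibitem{arthur} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq.\ Publ.\ 61, 2013.

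\bibitem{agikms} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'\i nguez, S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem{blmm} N.~Bergeron, Z.~Li, J.~Millson, C.~M\oe glin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent.\ Math.\ 208 (2017).

\bibitem{borel} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 7 (1974); part II in: Manifolds and Lie groups, Progr.\ Math.\ 14, 1981.

\bibitem{bw} A.~Borel, N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem{cop} S.~Canning, D.~Oprea, R.~Pandharipande, \emph{Tautological and non-tautological cycles on the moduli space of abelian varieties}, arXiv:2408.08718.

\bibitem{cpt} S.~Canning, D.~Petersen, O.~Ta\"\i bi, \emph{The low degree cohomology of compactifications of $\Acal_g$}, preprint.

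\bibitem{cl} G.~Chenevier, J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

\bibitem{cr} G.~Chenevier, D.~Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem.\ Amer.\ Math.\ Soc.\ 237 (2015).

\bibitem{franke} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 31 (1998).

\bibitem{freitag} E.~Freitag, \emph{Singular modular forms and theta relations}, Lecture Notes in Math.\ 1487, Springer, 1991.

\bibitem{fm} J.~Funke, J.~Millson, \emph{Boundary behaviour of special cohomology classes arising from the Weil representation}, J.\ Inst.\ Math.\ Jussieu 12 (2013).

\bibitem{gkrw} S.~Galatius, A.~Kupers, O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem{geer} G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999.

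\bibitem{gl} F.~Greer, C.~Lian, \emph{$d$-elliptic loci and the Torelli map}, preprint, 2024.

\bibitem{grobner} H.~Grobner, \emph{Residues of Eisenstein series and the automorphic cohomology of reductive groups}, Compos.\ Math.\ 149 (2013).

\bibitem{hain} R.~Hain, \emph{The rational cohomology ring of the moduli space of abelian $3$-folds}, Math.\ Res.\ Lett.\ 9 (2002).

\bibitem{ht} K.~Hulek, O.~Tommasi, \emph{The topology of $\Acal_g$ and its compactifications}, with an appendix by O.~Ta\"\i bi, in: Geometry of moduli, Abel Symp.\ 14, Springer, 2018.

\bibitem{iribar} A.~Iribar L\'opez, \emph{Noether--Lefschetz cycles on the moduli space of abelian varieties}, preprint, 2024.

\bibitem{kl} W.~van der Kallen, E.~Looijenga, \emph{Spherical complexes attached to symplectic lattices}, arXiv:1001.0883.

\bibitem{ls} J.-S.~Li, J.~Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math.\ J.\ 123 (2004).

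\bibitem{mw} C.~M\oe glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math.\ 113, 1995.

\bibitem{rs} J.~Rohlfs, B.~Speh, \emph{Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, in: On certain $L$-functions, Clay Math.\ Proc.\ 13, 2011.

\bibitem{sw} I.~Sierra, N.~Wahl, \emph{Homological stability for symplectic groups via algebraic arc complexes}, arXiv:2411.07895.

\bibitem{tshishiku} B.~Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J.\ Lie Theory 29 (2019).

\bibitem{vz} D.~Vogan, G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math.\ 53 (1984).

\bibitem{weissauer} R.~Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J.\ Reine Angew.\ Math.\ 343 (1983).

\end{thebibliography}

\end{document}
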